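\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\G}{\mathcal{G}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hol}{Hol}

\begin{document}

\title{\bf Stability of solitary waves below the harmonic map energy for planar Schr\"odinger maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{footnotesize}
\noindent{\bf Abstract.} We construct stable solitary waves for the energy-critical Schr\"odinger map equation
\[
m_t=m\times\Delta m,\qquad m:\R\times\R^2\to\Sp^2,
\]
by minimizing the energy with the spin deviation $n$ and the momentum $p$ prescribed independently. There is a constant $s_*$ such that the minimum is attained if $p^2/n>s_*$ and is not attained if $0<p^2/n<s_*$. It satisfies $2\sqrt3\,\pi\le s_*\le\|Q\|_{L^2}^2<4\pi$, where $Q$ is the ground state of the planar cubic Schr\"odinger equation. The minimizers are smooth, exponentially localized maps of degree zero, and their energies fill the interval $(s_*,8\pi)$. Since the least energy of a nonconstant harmonic map is $4\pi$, the scattering assertion of the threshold conjecture for Schr\"odinger maps is false. It fails on an open set of smooth initial data.

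\end{footnotesize}

\section{Introduction}

The magnetization of a thin isotropic ferromagnet is described, on scales much larger than the lattice spacing, by a field of unit vectors in the plane. The same model is used for the spin of a polarized quantum Hall system. In the absence of damping the field obeys the Landau--Lifshitz, or Schr\"odinger map, equation
\begin{equation}\label{SM}
m_t=m\times\Delta m,\qquad m=m(t,x,y)\in\Sp^2\subset\R^3 .
\end{equation}
We consider fields that approach $\e=(0,0,1)$ at infinity.

Let $\mathcal R_\alpha$ be the rotation through the angle $\alpha$ about $\e$. A \emph{solitary wave} is a nonconstant solution of the form
\begin{equation}\label{SW}
m(t,x,y)=\mathcal R_{\omega t}\,\Phi(x-vt,y).
\end{equation}
Such a wave travels with speed $v$ and precesses with frequency $\omega$. Formula \eqref{SW} solves \eqref{SM} exactly when the profile satisfies
\begin{equation}\label{EL}
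\Delta\Phi+|\nabla\Phi|^2\Phi=v\,\Phi\times\Phi_x-\omega(\e-\Phi_3\Phi).
\end{equation}
We ask whether localized solutions of \eqref{EL} with $v\neq0$ exist, which energies they have, and whether they are stable.

We work in the space
\[
Y=\{m:\R^2\to\Sp^2:\ m-\e\in H^1(\R^2;\R^3)\}
\]
with the $H^1$ distance. If $m_0\in Y$ and $m_0-\e\in H^\infty=\bigcap_jH^j$, then \eqref{SM} has a unique maximal solution with $m(0)=m_0$ and $m-\e\in C(I;H^\infty)$; see \cite{SSB,McG}. We call these solutions \emph{smooth}. We do not assume that $I=\R$, and use the following notion of stability.

\begin{definition}\label{defstab}
A set $\G\subset Y$ is stable if for each $\epsilon>0$ there is $\delta>0$ such that every smooth solution with $\dist(m(0),\G)<\delta$ satisfies $\dist(m(t),\G)<\epsilon$ throughout its interval of existence.
\end{definition}

Smooth solutions conserve the energy and the spin deviation
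\[
E(m)=\frac12\int_{\R^2}|\nabla m|^2,\qquad N(m)=\int_{\R^2}(1-m_3)=\frac12\int_{\R^2}|m-\e|^2 .
\]
They also conserve the degree $\frac1{4\pi}\int q(m)$, where $q(m)=m\cdot(m_x\times m_y)$. Let $X\subset Y$ be the set of maps of degree zero. On $X$ there is a further conserved quantity, the momentum
\begin{equation}\label{Pdef}
P(m)=\int_\R a_m(y)\,dy,\qquad a_m(y)=\int_{\R\times(y,\infty)}q(m).
\end{equation}
For rapidly decaying maps this is the moment $\int y\,q(m)$ of Papanicolaou and Tomaras \cite{PT}. We show in Lemma~\ref{mom} that it is defined on all of $X$.

We next recall what is known about \eqref{SM}. The energy is invariant under dilations, so the equation is energy-critical. The static solutions of finite energy are the harmonic maps, whose energy is $4\pi$ times the absolute value of the degree. Bejenaru, Ionescu, Kenig and Tataru proved global regularity for small energy \cite{BIKT1}. They also proved global existence and scattering for equivariant solutions with $E<4\pi$ \cite{BIKT2}. Solutions with energy slightly above $4\pi$ can blow up \cite{MRR,Pe}. The \emph{threshold conjecture} predicts that, without any symmetry assumption, solutions with $E<4\pi$ are global and scatter. A stronger form replaces $4\pi$ by $8\pi$ for maps of degree zero. We refer to \cite{BIKT2,DS,KTV} for discussions of the conjecture, and to \cite{DS} for the role of the space-time $L^4$ norm of $\nabla m$ as a controlling norm.

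For \emph{anisotropic} ferromagnets there are rigorous results on precessing waves \cite{GS} and on travelling waves \cite{LW,dL}. For the isotropic equation \eqref{SM}, the closest earlier work known to us is in the physics literature. Cooper \cite{Co} computed numerically a branch of waves \eqref{SW} with given $N$ and $P$. It leads from a droplet of spin waves to a skyrmion--antiskyrmion pair. Its small-amplitude end is formally governed by the cubic Schr\"odinger equation, and the energy there is about $0.93\cdot4\pi$; see also \cite{IZY}. We claim no priority for this picture, or for the perturbative small-amplitude regime. Our purpose is to prove existence, energy minimality and stability along the whole branch, with no small parameter.

The use of independent constraints follows Bhattarai's work on three coupled Schr\"odinger equations \cite{Bh}, which builds on \cite{AB} and on the argument of Cazenave and Lions \cite{CL}. In \cite{Bh} each conserved mass is prescribed separately. Splitting of minimizing sequences is excluded by fusing two pieces into one competitor. The constraints add, while the energy drops by a fixed fraction of a derivative norm, which is shown separately to stay away from zero. The fusion in \cite{Bh} is a symmetric rearrangement. We cannot use it, because it would destroy the phase that carries the momentum. Our scaling argument resembles it in one case: for two copies of one symmetric decreasing profile, the rearrangement is simply a stretching by the factor two. This operation makes sense for maps into $\Sp^2$, and it doubles both $N$ and $P$ if it is performed across the direction of motion. Dilation invariance and a reflection argument reduce a general splitting to one that can be treated by stretching. The lower bound for the derivative norm comes from viewing each horizontal line as a loop on the sphere.

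Several other ideas are borrowed. Reflections and one-directional dilations are familiar tools for Gross--Pitaevskii travelling waves \cite{BGS,CM}. The proof of symmetry follows Lopes \cite{Lo}. The use of an energy gap to prevent a change of degree goes back to Brezis and Coron \cite{BC}; see also \cite{Me}.

To describe the results, let $n>0$ and $p\ne0$, and put
\begin{align*}
\lambda(n,p)&=\inf\{E(m):\ m\in X,\ N(m)=n,\ P(m)=p\},\\
\G_{n,p}&=\{m\in X:\ N(m)=n,\ P(m)=p,\ E(m)=\lambda(n,p)\}.
\end{align*}
A sequence $m_k\in X$ is \emph{minimizing} for $\lambda(n,p)$ if $N(m_k)\to n$, $P(m_k)\to p$ and $E(m_k)\to\lambda(n,p)$. We also set
\begin{equation}\label{Mdef}
M=\inf_{w\in H^1(\R^2;\R)\setminus\{0\}}\frac{2\|\nabla w\|_2^2\,\|w\|_2^2}{\|w\|_4^4}.
\end{equation}
By \cite{We}, $M=\|Q\|_2^2\approx11.70$, where $Q$ is the ground state of $-\Delta Q+Q=Q^3$ in $\R^2$. We need only an upper bound. For $w=(1+x^2+y^2)^{-2}$ one has $\|\nabla w\|_2^2=4\pi/5$, $\|w\|_2^2=\pi/3$ and $\|w\|_4^4=\pi/7$, so that $M\le56\pi/15$.

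We prove in Theorem~\ref{exist} that there is a constant $s_*$ with
\begin{equation}\label{bracket}
2\sqrt3\,\pi\le s_*\le M\le\frac{56\pi}{15}<4\pi
\end{equation}
and with the following properties. If $p^2/n>s_*$, all minimizing sequences are relatively compact up to translations. If $0<p^2/n<s_*$, there is no minimizer. Every number in $(s_*,8\pi)$ is the energy of a minimizer. Theorem~\ref{props} shows that the minimizers are analytic, exponentially localized solutions of \eqref{EL}. Theorem~\ref{stab} shows that $\G_{n,p}$ is stable, and Theorem~\ref{noscat} disproves the scattering assertion in both forms of the threshold conjecture. We do not determine $s_*$ within the range \eqref{bracket}, although the formal picture suggests $s_*=M$. Nor do we address the other assertion of the conjecture, that solutions with $E<4\pi$ exist for all time.

\medskip
\noindent{\bf Notation.} We write $\|\cdot\|_r$ for the $L^r$ norm and $B_R$ for the disc of radius $R$ about the origin. The letters $c,C$ denote positive constants that may change from line to line. For $m\in Y$ we put $\rho=1-m_3$ and
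\[
h_1(y)=\frac12\int_\R|m_x|^2dx,\qquad h_2(y)=\frac12\int_\R|m_y|^2dx,\qquad \nu(y)=\int_\R\rho\,dx .
\]
We set $E_j=\int h_j\,dy$, so that $E=E_1+E_2$. If $\varphi$ is the longitude on $\Sp^2$, the area form is $d\rho\wedge d\varphi$, and its pull-back by $m$ is $q(m)\,dx\wedge dy$. The form $\rho\,d\varphi=(m_1dm_2-m_2dm_1)/(1+m_3)$ is smooth away from $-\e$. We say that $m$ has \emph{compact support} if $m=\e$ outside a bounded set. Finally, $\osc a=\sup a-\inf a$.

\section{The Variational Problem}\label{secvar}

Smooth maps with compact support are dense in $Y$. This is the approximation argument of \cite{SU}: one mollifies, cuts off at infinity and projects onto the sphere. The map $m\mapsto q(m)$ is continuous from $Y$ to $L^1$. Hence the degree is a continuous integer-valued function on $Y$, and
\begin{equation}\label{top}
4\pi|\deg m|\le\int|q(m)|\le2\sqrt{E_1E_2}\le E(m).
\end{equation}

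We begin with the restrictions of a map to horizontal lines. Let $\Pi:\Sp^3\subset\mathbb C^2\to\Sp^2\subset\mathbb C\times\R$ be the Hopf map, $\Pi(z)=(2\bar z_1z_2,|z_1|^2-|z_2|^2)$. A \emph{loop} is a map $\gamma:\R\to\Sp^2$ with $\gamma-\e\in H^1(\R)$. It has a horizontal lift $z\in H^1_{\rm loc}(\R;\Sp^3)$, unique up to a constant phase, which satisfies
\[
\Pi(z)=\gamma,\qquad \bar z_1z_1'+\bar z_2z_2'=0,\qquad |z'|=\tfrac12|\gamma'|,\qquad |z_2|^2=\tfrac12(1-\gamma_3).
\]
The second relation says that $z'$ is a complex multiple of $(-\bar z_2,\bar z_1)$. Therefore
\begin{equation}\label{z1}
|z_1'|=\tfrac12|z_2|\,|\gamma'|\in L^1(\R).
\end{equation}
So $z_1$ has limits of modulus one at $\pm\infty$, and we define $\Hol(\gamma)=z_1(+\infty)/z_1(-\infty)$.

\begin{lem}\label{hol}
{\rm(i)} If $\gamma_k,\gamma$ are loops, $\|\gamma_k'\|_2$ is bounded and $\|\gamma_k-\gamma\|_2\to0$, then $\Hol(\gamma_k)\to\Hol(\gamma)$.

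\noindent{\rm(ii)} If $m\in Y$, then for almost every $y$,
\begin{equation}\label{holform}
\Hol(m(\cdot,y))=e^{-ia_m(y)/2}
\end{equation}
and
\begin{equation}\label{slice}
4\,|\sin(a_m(y)/4)|\le\sqrt{h_1(y)\nu(y)} .
\end{equation}
\end{lem}

\begin{proof}
(i) The horizontal lifts $z^k$ are bounded in $H^1_{\rm loc}$. Any subsequence therefore has a further subsequence that converges, locally uniformly and weakly in $H^1_{\rm loc}$, to a horizontal lift of $\gamma$. By \eqref{z1}, the variation of $z^k_1$ on $\{|x|>R\}$ is at most $C\|\gamma_k-\e\|_{L^2(|x|>R)}$. This tends to zero as $R\to\infty$, uniformly in $k$, and the claim follows.

(ii) Suppose first that $m$ is smooth with compact support. Choose a smooth $Z:\R^2\to\Sp^3$ with $\Pi(Z)=m$, and let $A=-i(\bar Z_1dZ_1+\bar Z_2dZ_2)$. This is a real form with $dA=\frac12q(m)\,dx\wedge dy$. Along a horizontal line, $\exp(-i\int A)Z$ is a horizontal lift. Apply Stokes' theorem on $[-R,R]\times[y,R]$ with $R$ large. On the top and the vertical sides, $Z=(e^{i\chi},0)$ and $A=d\chi$. Thus
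\[
\tfrac12a_m(y)=\int_{[-R,R]\times\{y\}}A+\chi(-R,y)-\chi(R,y),
\]
which is \eqref{holform}.

For general $m$, take smooth approximations $m_k$ with compact support. Then $a_{m_k}\to a_m$ uniformly. Along a subsequence, $m_k(\cdot,y)-m(\cdot,y)\to0$ in $H^1(\R)$ for almost every $y$. So (i) gives \eqref{holform}.

Finally, \eqref{z1} and the Cauchy--Schwarz inequality give
\[
2|\sin(a_m(y)/4)|=|\Hol(m(\cdot,y))-1|\le\int_\R|z_1'|\,dx\le\tfrac12\sqrt{h_1(y)\nu(y)}.\qedhere
\]
\end{proof}

Equality in \eqref{slice} is the dispersion relation of the one-dimensional solitons of Tjon and Wright \cite{TW}. For $m\in X$ we write
\[
\sigma(m)=P(m)^2/N(m)\quad\text{if }m\not\equiv\e,\qquad \sigma(\e)=0 .
\]
The next lemma justifies this definition.

\begin{lem}\label{mom}
For $m\in X$ the function $a_m$ is integrable, and
\begin{equation}\label{osc}
\sup|a_m|\le\osc a_m\le\sqrt{E_1E_2}\le E(m)/2 .
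\end{equation}
The momentum is continuous on $X$ and invariant under translations. If $E(m)<8\pi$, then, with $\beta=a_m/4$ and $b=\sqrt{E_1E_2}/4\le E(m)/8$,
\begin{equation}\label{sig}
\sigma(m)\le\int_\R\Big(\frac{\beta}{\sin\beta}\Big)^2h_1\,dy\le\Big(\frac{b}{\sin b}\Big)^2E_1 .
\end{equation}
\end{lem}

\begin{proof}
The function $a_m$ is absolutely continuous. It tends to zero at both ends, since the degree is zero. Its total variation is therefore at least $2\osc a_m$, and \eqref{top} gives \eqref{osc}.

By \eqref{slice}, $|a_m|\le\frac\pi2\sqrt{h_1\nu}$ almost everywhere on the set where $|a_m|\le2\pi$. This set contains all large $|y|$, so $a_m\in L^1$. If $m_k\to m$ in $X$, then $a_{m_k}\to a_m$ uniformly. The same bound shows that $\limsup_k\int_{|y|>R}|a_{m_k}|\to0$ as $R\to\infty$. Hence $P(m_k)\to P(m)$. Translation invariance is clear from \eqref{Pdef}.

If $E(m)<8\pi$, then $|\beta|\le b<\pi$, and \eqref{slice} reads $|a_m|\le(\beta/\sin\beta)\sqrt{h_1\nu}$. Integration and the Cauchy--Schwarz inequality give \eqref{sig}.
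\end{proof}

Linear spin waves with a single wave vector along the $x$-axis have $E=\sigma$. At low energy no map does better.

\begin{lem}\label{small}
If $m\in X$ and $E(m)\le2\sqrt3\,\pi$, then $\sigma(m)\le E(m)$.
\end{lem}

\begin{proof}
We have $|a_m'|\le2\sqrt{h_1h_2}$, that is, $|\beta'|^2\le h_1h_2/4$. Let $\tilde h=h_1+\epsilon e^{-y^2}$ and $T=\int\tilde h$. Use $t=\int_{-\infty}^y\tilde h\in(0,T)$ as a new variable. Then $\int_0^T|d\beta/dt|^2dt\le E_2/4$, and $\beta$ vanishes at both endpoints. Wirtinger's inequality gives $\int\beta^2\tilde h\,dy\le T^2E_2/(4\pi^2)$. Letting $\epsilon\to0$, we get
\begin{equation}\label{wirt}
\int_\R\beta^2h_1\,dy\le\frac{E_1^2E_2}{4\pi^2}.
\end{equation}

For $|\beta|<\pi$,
\[
\Big(\frac\beta{\sin\beta}\Big)^2-1=\sum_{j\ge1}\frac{2(2j-1)\zeta(2j)}{\pi^{2j}}\beta^{2j}=\frac{\beta^2}3+\frac{\beta^4}{15}+\cdots .
\]
The ratio of the second coefficient to the first is $1/5$. The later ratios are at most $5/(3\pi^2)<1/5$. Put $L=2\sqrt3\,\pi$. Since $\beta^2\le E_1E_2/16\le L^2/64<5$, the series is at most $\frac13\beta^2(1-E_1E_2/80)^{-1}$. From \eqref{sig} and \eqref{wirt},
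\[
\sigma(m)\le E_1+E_2\,\frac{E_1^2/L^2}{1-E_1E_2/80}.
\]
As $E_1+E_2\le L$ and $L^2<160$, we have $1-E_1^2/L^2\ge2E_1E_2/L^2\ge E_1E_2/80$. The last fraction is thus at most one.
\end{proof}

The dilation $m\mapsto m(\cdot/\ell)$ takes $(E,N,P)$ to $(E,\ell^2N,\ell P)$. The reflection $x\mapsto-x$ changes only the sign of $P$. Consequently
\[
\lambda(n,p)=\Lambda(p^2/n),\qquad\text{where}\quad\Lambda(s)=\inf\{E(m):\ m\in X,\ \sigma(m)=s\},\quad s\ge0 .
\]

For $m\in Y$ and $c\in\R$ define $m_c^\pm(x,y)=m(x,c\pm|y-c|)$. These maps lie in $X$, because $q(m_c^\pm)$ is odd in $y-c$. If $m\in X$, then $a_{m_c^\pm}(y)=a_m(c\pm|y-c|)$. In that case $E$, $N$ and $P$ of $m_c^\pm$ are twice the integrals of $h_1+h_2$, $\nu$ and $a_m$ over $\{\pm(y-c)>0\}$. Hence, by the Cauchy--Schwarz inequality,
\begin{equation}\label{refl}
E(m_c^+)+E(m_c^-)=2E(m),\qquad \sigma(m_c^+)+\sigma(m_c^-)\ge2\sigma(m).
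\end{equation}

\begin{lem}\label{mono}
If $m\in X$ and $\sigma(m)>s>0$, then $E(m)>\Lambda(s)$. In particular, $\Lambda$ is nondecreasing.
\end{lem}

\begin{proof}
Choose $c_0$ with $E(m_{c_0}^\pm)=E(m)$. By \eqref{refl} we may assume that $\sigma(m^+_{c_0})\ge\sigma(m)$, the other case being symmetric. The function $c\mapsto\sigma(m_c^+)$ is continuous where $m_c^+\not\equiv\e$. By Lemma~\ref{small} it is also continuous at the remaining points, and it tends to zero as $c\to\infty$. So $\sigma(m_c^+)=s$ for some $c>c_0$.

The energy of $m$ in the strip $c_0<y<c$ is positive. Otherwise $m=\e$ there, and $\sigma(m_c^+)=\sigma(m_{c_0}^+)$. Thus $\Lambda(s)\le E(m_c^+)<E(m)$.
\end{proof}

\begin{lem}\label{bounds}
For every $s>0$,
\[
\min\{s,2\sqrt3\,\pi\}\le\Lambda(s)\le s\qquad\text{and}\qquad\Lambda(s)<8\pi .
\]
Moreover, $\Lambda(s)<s$ for $s>M$, and $\Lambda(s)\to8\pi$ as $s\to\infty$.
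\end{lem}

\begin{proof}
The lower bound is Lemma~\ref{small}. For the first upper bound, take a real $w\in C_c^\infty(\R^2)$ with $\|w\|_2^2=s$. For small $\epsilon>0$ put $w_\epsilon=\epsilon w(\epsilon\,\cdot)$ and
\[
m_1+im_2=w_\epsilon\sqrt{2-w_\epsilon^2}\;e^{ix},\qquad m_3=1-w_\epsilon^2 .
\]
This map omits $-\e$, and the pull-back of $\rho\,d\varphi$ is $w_\epsilon^2dx$. By Stokes' theorem, $m\in X$ and $a_m(y)=\int w_\epsilon^2\,dx$. So $N(m)=P(m)=\sigma(m)=s$, while
\[
E(m)=\int\Big(\frac{2|\nabla w_\epsilon|^2}{2-w_\epsilon^2}+w_\epsilon^2-\frac{w_\epsilon^4}2\Big)
=s+\epsilon^2\Big(\|\nabla w\|_2^2-\frac12\|w\|_4^4\Big)+O(\epsilon^4).
\]
Hence $\Lambda(s)\le s$. If $s>M$, then \eqref{Mdef} allows us to choose $w$ so that the coefficient of $\epsilon^2$ is negative. This gives $\Lambda(s)<s$.

Next let $\eta\in C_c^\infty(B_2;[0,1])$ equal one on $B_1$. For large $d$ put $R=d^2$, and define $U\in Y$ by
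\[
\frac{U_1+iU_2}{1+U_3}=\frac{\eta(x/R,y/R)}{x+iy}.
\]
In $B_R$ the density $q(U)$ has one sign, and
\[
|q(U)|=\tfrac12|\nabla U|^2=4(1+x^2+y^2)^{-2}.
\]
The integral of the last function is $4\pi$ over $\R^2$, is $2\pi$ over $B_1$, and is at least $cd^{-2}$ over $\{y<-d\}$. The energy of $U$ outside $B_R$ is at most $CR^{-2}$, and $N(U)\le C\log R$. For $m=U^+_{-d}\in X$ and large $d$ we obtain
\begin{gather*}
E(m)\le8\pi-cd^{-2}+Cd^{-4}<8\pi,\qquad N(m)\le C\log d,\\
|P(m)|=2\Big|\int_{y>-d}(y+d)\,q(U)\Big|\ge4\pi(d-1)-C/R .
\end{gather*}
Thus $\sigma(m)\to\infty$ as $d\to\infty$, and Lemma~\ref{mono} gives $\Lambda(s)<8\pi$ for all $s$.

Finally, \eqref{sig} shows that $\sigma$ is bounded on $\{E\le8\pi-\epsilon\}$ for each $\epsilon>0$. So $\Lambda(s)\to8\pi$.
\end{proof}

We define
\[
s_*=\sup\{s>0:\ \Lambda(s)=s\}.
\]
By Lemma~\ref{bounds}, this number satisfies \eqref{bracket}, and $\Lambda(s)<s$ for $s>s_*$. The next two lemmas play the roles of Lemmas 2.2 and 2.7 of \cite{Bh}.

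\begin{lem}\label{deriv}
If $s>s_*$, $\sigma(m_k)=s$ and $E(m_k)\to\Lambda(s)$, then $\liminf_kE_2(m_k)>0$.
\end{lem}

\begin{proof}
If $E_2(m_k)\to0$ along a subsequence, then $b\to0$ in \eqref{sig}. This gives $s\le\Lambda(s)$, a contradiction.
\end{proof}

\begin{lem}\label{subadd}
The function $\Lambda$ is continuous on $[0,\infty)$, and $\Lambda(s)/s$ is nonincreasing. In particular, $\Lambda(s)=s$ on $[0,s_*]$. If $s_1,s_2>0$ and $s_1+s_2\ge s>s_*$, then
\begin{equation}\label{strict}
\Lambda(s)<\Lambda(s_1)+\Lambda(s_2).
\end{equation}
\end{lem}

\begin{proof}
For $\kappa>1$ let $m^\kappa(x,y)=m(x,y/\kappa)$. This multiplies each of $N$, $P$ and $\sigma$ by $\kappa$, whereas
\begin{equation}\label{gain}
E(m^\kappa)=\kappa E(m)-(\kappa-\kappa^{-1})E_2(m).
\end{equation}
Together with Lemma~\ref{mono}, this gives $\Lambda(t)\le\Lambda(\kappa t)\le\kappa\Lambda(t)$. Since also $0\le\Lambda(t)\le t$, the first assertions follow.

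If $t>s_*$, then \eqref{gain} and Lemma~\ref{deriv} give $\Lambda(\kappa t)<\kappa\Lambda(t)$. If $0<t\le s_*$, then $\Lambda(t)/t=1$. In both cases,
\[
\Lambda(t)>t\,\Lambda(s)/s\qquad\text{for }0<t<s,\ s>s_* .
\]
This proves \eqref{strict} when $s_1,s_2<s$. If one of $s_1,s_2$ is at least $s$, then \eqref{strict} holds because $\Lambda$ is nondecreasing and positive on $(0,\infty)$.
\end{proof}

Note that $(p_1+p_2)^2/(n_1+n_2)\le p_1^2/n_1+p_2^2/n_2$. So \eqref{strict} contains the strict subadditivity inequality
\[
\lambda(n_1+n_2,p_1+p_2)<\lambda(n_1,p_1)+\lambda(n_2,p_2)
\]
for all $n_j>0$ and $p_j\ne0$ with $(p_1+p_2)^2>s_*(n_1+n_2)$.

\section{Existence of Solitary Waves}

A minimizing sequence could lose compactness by spreading out, by concentrating a harmonic map at a point, or by separating into distant pieces. The next three lemmas deal with these possibilities in turn.

\begin{lem}\label{vanish}
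Let $s=p^2/n>s_*$, and let $m_k$ be minimizing for $\lambda(n,p)$. After translations and along a subsequence, $m_k-\e\rightharpoonup m-\e$ in $H^1$, where $m\in Y$ and $m\not\equiv\e$.
\end{lem}

\begin{proof}
Fix $\delta\in(0,1/2)$ with $(1+\delta)\Lambda(s)<8\pi$ and $\Lambda(s)<(1-\delta/2)s$. We claim that every $m\in X$ with $(1+\delta)E(m)<8\pi$ satisfies
\begin{equation}\label{Pest}
|P(m)|\le(1-\delta/2)^{-1/2}\sqrt{N(m)E(m)}+C\delta^{-2}\|\rho\|_2 .
\end{equation}

Choose a smooth $f$ on $[0,2]$ such that $f(\rho)=\rho$ on $[0,\delta]$, $f=0$ near $2$, and $-\delta\le f'\le1$. The form $\mu=f(\rho)\,d\varphi$ is smooth on $\Sp^2$ and vanishes at $\e$. Let $\tilde a(y)$ be its integral along the loop $m(\cdot,y)$. Stokes' theorem and approximation by smooth maps give
\[
\tilde a(y)=\int_{\R\times(y,\infty)}f'(\rho)\,q(m)\quad\text{for a.e. }y,\qqu\int_{\R^2}f'(\rho)\,q(m)=0 .
\]
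Thus $(1-f'(\rho))q(m)$ has integral zero over $\R^2$. It follows that
\[
|a_m-\tilde a|\le\tfrac12(1+\delta)E(m)<4\pi .
\]

Let $S=\{y:\sup_x\rho(x,y)>\delta\}$. For almost every $y\notin S$, a horizontal lift of $m(\cdot,y)$ is
\[
z=e^{i\chi}\Big(\sqrt{1-\rho/2},\ \frac{m_1+im_2}{\sqrt{2(2-\rho)}}\Big),\qquad \chi_x=-\tfrac12\,\mu(m_x).
\]
Its holonomy is $e^{-i\tilde a(y)/2}$. By \eqref{holform}, $a_m(y)-\tilde a(y)\in4\pi\mathbb Z$, and so $a_m(y)=\tilde a(y)$. On such a line $|\mu(m_x)|\le\sqrt{\rho/(2-\rho)}\,|m_x|$, whence
\[
|a_m(y)|\le(1-\delta/2)^{-1/2}\sqrt{h_1(y)\nu(y)} .
\]
On $S$ we use $|a_m|\le4\pi$. Since $\sup_x\rho^2\le\int\rho|\rho_x|\,dx$, we have $\delta^2|S|\le\|\rho\|_2\sqrt{2E(m)}$. Integration in $y$ now proves \eqref{Pest}.

Apply \eqref{Pest} to $m_k$. As $|p|=\sqrt{ns}$, the choice of $\delta$ gives $\liminf_k\|m_k-\e\|_4>0$. The sequence $m_k-\e$ is bounded in $H^1$. By Lions' lemma \cite[Lemma I.1]{Li}, a bounded sequence in $H^1(\R^2)$ that does not tend to zero in $L^4$ has a translated subsequence with a nonzero weak limit.
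\end{proof}

\begin{lem}\label{weak}
Suppose that $u_k\in X$ equal $\e$ outside a fixed disc, that $\sup_kE(u_k)<8\pi$, and that $u_k-\e\rightharpoonup u-\e$ in $H^1$. Then $u\in X$ and $P(u_k)\to P(u)$.
\end{lem}

\begin{proof}
It suffices to prove this along a subsequence of any given subsequence. The functions $a_{u_k}$ are supported in a fixed interval and have uniformly bounded variation. By Helly's theorem we may assume that they converge pointwise and boundedly to a function $a$. By \eqref{osc}, $\osc a<4\pi$.

By Rellich's theorem we may also assume that $u_k(\cdot,y)-u(\cdot,y)\to0$ in $L^2(\R)$ for almost every $y$. By Fatou's lemma, $\liminf_k\|\partial_xu_k(\cdot,y)\|_2<\infty$ for almost every $y$. Lemma~\ref{hol}, applied along a subsequence that depends on $y$, shows that $a(y)-a_u(y)\in4\pi\mathbb Z$ almost everywhere.

The function $a_u$ is uniformly continuous. So $a-a_u$ has oscillation less than $4\pi$ on every interval of some fixed small length. It is therefore constant almost everywhere, and it vanishes for large $y$. Hence $a_u=a$ almost everywhere. Letting $y\to-\infty$ gives $\deg u=0$, and dominated convergence gives $P(u_k)\to P(u)$.
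\end{proof}

\begin{lem}\label{split}
Let $m_k$ be minimizing for $\lambda(n,p)$, and suppose that $m_k-\e\rightharpoonup m-\e$ in $H^1$. Then $m\in X$, and there are maps $w_j\in X$ with
\[
N(w_j)\to n-N(m),\qquad P(w_j)\to p-P(m),\qquad \limsup_jE(w_j)\le\lambda(n,p)-E(m).
\]
\end{lem}

\begin{proof}
Write $D(m)=|\nabla m|^2+|m-\e|^2$, and let $\epsilon>0$ be small. By Fatou's lemma, $R\mapsto\liminf_k\int_{\partial B_R}D(m_k)$ is integrable on $(0,\infty)$. We can therefore find $R>2$ and a subsequence such that the traces of $m_k$ lie in $H^1(\partial B_R)$ and
\[
\int_{\partial B_R}D(m_k)\le\epsilon,\qquad\int_{\R^2\setminus B_R}D(m)\le\epsilon .
\]
In particular, $|m_k-\e|\le C\sqrt\epsilon$ on $\partial B_R$. Here and below $C$ is independent of $k$, $R$ and $\epsilon$. In polar coordinates $(r,\vartheta)$ define
\[
g_k=\frac{G_k}{|G_k|},\qquad G_k(r,\vartheta)=\e+(1-|r-R|)_+\big(m_k(R,\vartheta)-\e\big).
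\]
Then $g_k=m_k$ on $\partial B_R$, and $\int D(g_k)\le C\epsilon$. By \eqref{top} and Lemma~\ref{small}, $g_k\in X$ and $|P(g_k)|\le C\epsilon$.

Let $u_k$ equal $m_k$ in $B_R$ and $g_k$ outside. Let $\tilde u_k$ equal $g_k$ in $B_R$ and $m_k$ outside. These maps belong to $Y$, and
\begin{equation}\label{add}
F(u_k)+F(\tilde u_k)=F(m_k)+F(g_k)
\end{equation}
for $F=E$, for $F=N$, and pointwise for $F=q$. In particular, the degrees of $u_k$ and $\tilde u_k$ add up to zero. Since $\lambda(n,p)<8\pi$, the sum $E(u_k)+E(\tilde u_k)$ stays below a constant less than $8\pi$ when $\epsilon$ is small and $k$ is large. By \eqref{top}, both degrees vanish. Then \eqref{add} also holds for $F=P$, because \eqref{Pdef} is linear in $q$.

Along a further subsequence, $u_k-\e\rightharpoonup u-\e$ in $H^1$. We have $u=m$ in $B_R$ and $\|u-m\|_{H^1}^2\le C\epsilon$. Lemma~\ref{weak} gives $u\in X$ and $P(u_k)\to P(u)$. Also $N(u_k)\to N(u)$ and $\liminf_kE(u_k)\ge E(u)$. By \eqref{add}, for large $k$,
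\[
|N(\tilde u_k)+N(u)-n|+|P(\tilde u_k)+P(u)-p|\le C\epsilon,\qquad E(\tilde u_k)+E(u)\le\lambda(n,p)+C\epsilon .
\]
Take $\epsilon=1/j$, and let $w_j$ be one such $\tilde u_k$. The corresponding maps $u$ converge to $m$ in $Y$. The conclusion follows from the continuity of the degree and of $E$, $N$ and $P$.
\end{proof}

We can now solve the minimization problem.

\begin{thm}\label{exist}
The constant $s_*$ satisfies \eqref{bracket}. Let $n>0$, $p\neq0$ and $s=p^2/n$.
\begin{enumerate}
\item If $s>s_*$, every minimizing sequence for $\lambda(n,p)$ has a subsequence which, after translations, converges in $Y$ to an element of $\G_{n,p}$. In particular, $\G_{n,p}$ is nonempty and compact up to translations.
\item If $s<s_*$, then $\lambda(n,p)=s$ and $\G_{n,p}$ is empty.
\item The minimal energy $\lambda(n,p)=\Lambda(s)$ defines an increasing homeomorphism $\Lambda$ from $(s_*,\infty)$ onto $(s_*,8\pi)$.
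\end{enumerate}
\end{thm}

\begin{proof}
The bounds \eqref{bracket} were obtained in Section~\ref{secvar}.

1. Take $m\not\equiv\e$ from Lemma~\ref{vanish} and $w_j$ from Lemma~\ref{split}. By \eqref{sig}, the numbers $\sigma(w_j)$ are bounded, and we may assume that they converge to some $s_2\ge0$. Put $s_1=\sigma(m)$. Then
\[
|p|\le\sqrt{s_1N(m)}+\sqrt{s_2(n-N(m))}\le\sqrt{(s_1+s_2)n},
\]
so $s\le s_1+s_2$. Since $\Lambda$ is continuous, Lemma~\ref{split} also gives
\begin{equation}\label{rev}
\Lambda(s_1)+\Lambda(s_2)\le E(m)+\Lambda(s_2)\le\Lambda(s).
\end{equation}
As $E(m)>0$ and $\Lambda$ is nondecreasing, we have $s_2<s$, and hence $s_1>0$. Comparing \eqref{rev} with \eqref{strict}, we find $s_2=0$.

It follows that $P(w_j)\to0$, so $P(m)=p$. If $N(m)<n$, then $\sigma(m)>s$, and Lemma~\ref{mono} gives $E(m)>\Lambda(s)$, contrary to \eqref{rev}. Thus $N(m)=n$ and $E(m)=\Lambda(s)$. Since $\|m-\e\|_{H^1}^2=2N(m)+2E(m)$, the $H^1$ norms converge, and the weak convergence is strong.

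2. Lemma~\ref{subadd} gives $\Lambda(s)=s$. A minimizer $m$ would have $E_2(m)>0$, because $m-\e$ is a nonzero element of $H^1(\R^2)$. Then \eqref{gain} with $\kappa=s_*/s$ would give $\Lambda(s_*)<s_*$, which is false.

3. Let $s>t\ge s_*$. Applying Lemma~\ref{mono} to a minimizer for $\Lambda(s)$, we get $\Lambda(s)>\Lambda(t)$. The rest follows from Lemmas~\ref{bounds} and~\ref{subadd}.
\end{proof}

It remains to identify the minimizers as profiles of solitary waves.

\begin{thm}\label{props}
Let $s=p^2/n>s_*$ and $\Phi\in\G_{n,p}$. Then $\Phi$ is a real analytic solution of \eqref{EL} with
\begin{equation}\label{mult}
v=\frac{2\tau p}{n},\qquad\omega=\frac{\tau p^2}{n^2},\qquad 0<\tau\le\frac{\Lambda(s)}s<1 .
\end{equation}
In particular, $0<v^2<4\omega$. The function $\Phi-\e$ and all its derivatives decay exponentially. After a translation, $\Phi$ is even in $y$.
\end{thm}

\begin{proof}
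For a smooth one-parameter family of maps $m$, with derivative $\dot m$ in the parameter, Cartan's formula gives
\begin{equation}\label{qdot}
\dot q=\partial_x\big(m\cdot(\dot m\times m_y)\big)-\partial_y\big(m\cdot(\dot m\times m_x)\big).
\end{equation}
For $\xi\in C_c^\infty(\R^2;\R^3)$ let $\Phi_\xi=\exp(\xi\times)\Phi$, the map obtained by rotating $\Phi$ pointwise with rotation vector $\xi$. It lies in $X$, and
\[
P(\Phi_\xi)-P(\Phi)=\int y\,\big(q(\Phi_\xi)-q(\Phi)\big).
\]
So $E(\Phi_\xi)$, $N(\Phi_\xi)$ and $P(\Phi_\xi)$ are smooth functions of $\xi$ on each finite-dimensional subspace. Writing $\psi=\xi\times\Phi$, their derivatives at $\xi=0$ are
\[
dE=\int\nabla\Phi\cdot\nabla\psi,\qquad dN=-\int\e\cdot\psi,\qquad dP=-\int(\Phi\times\Phi_x)\cdot\psi .
\]
The last formula follows from \eqref{qdot} by approximating $\Phi$ with smooth maps.

The functional $d\sigma=(2p/n)\,dP-(p/n)^2dN$ is not zero. Otherwise we would have $2\Phi\times\Phi_x=(p/n)(\e-\Phi_3\Phi)$. The scalar product with $\Phi_x$ would then give $\partial_x\Phi_3=0$, and hence $\Phi\equiv\e$. The multiplier rule therefore yields $dE=\tau\,d\sigma$ for some $\tau\in\R$. By density this identity holds for all compactly supported $\xi\in H^1\cap L^\infty$. Taking $\xi=\Phi\times\phi$ with $\phi\in C_c^\infty(\R^2;\R^3)$, we obtain \eqref{EL} in the weak sense, with $v$ and $\omega$ as in \eqref{mult}.

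For regularity we use \cite[Theorem 1.1]{ST}. It states that if $W\in H^1(B_1;\R^3)$ solves $-\Delta W=\Omega\cdot\nabla W+f$, with $\Omega\in L^2$ antisymmetric and $f\in L^{3/2}$, then $W\in W^{2,3/2}_{\rm loc}(B_1)$. If moreover $\|\Omega\|_2$ is sufficiently small, then
\[
\|W\|_{W^{2,3/2}(B_{1/2})}\le C\big(\|f\|_{L^{3/2}(B_1)}+\|W\|_{L^1(B_1)}\big).
\]
On every unit disc, \eqref{EL} has this form with $W=\Phi-\e$, with $\Omega_{ij}=\Phi_i\nabla\Phi_j-\Phi_j\nabla\Phi_i$, and with $|f|\le C(|\nabla W|+|W|)$. Thus $\nabla\Phi\in L^6_{\rm loc}$, and the equation gives $\Phi\in W^{2,3}_{\rm loc}$. Schauder estimates then show that $\Phi$ is smooth. The same estimates on discs tending to infinity show that $W$ and all its derivatives tend to zero at infinity. As a smooth solution of an analytic elliptic system, $\Phi$ is analytic \cite{Mo}.

To estimate $\tau$, choose $\xi$ with $d\sigma=1$, and put $s_t=\sigma(\Phi_{t\xi})=s+t+O(t^2)$. For small $t>0$ we have $E(\Phi_{t\xi})\ge\Lambda(s_t)\ge\Lambda(s)$, so $\tau\ge0$. For small $t<0$, Lemma~\ref{subadd} gives $E(\Phi_{t\xi})\ge s_t\Lambda(s)/s$, so $\tau\le\Lambda(s)/s$. If $\tau=0$, then $\Phi$ is a harmonic map of finite energy. Such maps satisfy $E=4\pi|\deg|$ \cite{SaU,EW}, so $\Phi$ would be constant. This proves \eqref{mult}.

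The function $u=\Phi_1+i\Phi_2$ satisfies
\[
\Delta u=iv(\Phi_3u_x-u\,\partial_x\Phi_3)+(\omega\Phi_3-|\nabla\Phi|^2)u .
\]
Consequently
\[
\tfrac12\Delta|u|^2\ge|\nabla u|^2-|v||u||u_x|+(\omega\Phi_3-|\nabla\Phi|^2)|u|^2
\ge\Big(\omega\Phi_3-\frac{v^2}4-|\nabla\Phi|^2\Big)|u|^2 .
\]
Since $\omega>v^2/4$, we get $\Delta|u|^2\ge c^2|u|^2$ outside a large disc. The maximum principle gives $|u|^2\le Ce^{-cr}$, where $r=\sqrt{x^2+y^2}$. Hence $\Phi-\e$ decays exponentially. All its derivatives are bounded, so they also decay exponentially, by interpolation on unit discs.

Finally, choose $c\in\R$ with $E(\Phi_c^\pm)=\Lambda(s)$. By \eqref{refl}, one of these two maps has $\sigma\ge s$, and by Lemma~\ref{mono} it has $\sigma=s$. It is then a minimizer for its own values of $N$ and $P$, so it is analytic. It agrees with $\Phi$ on a half-plane, and hence everywhere. Thus $\Phi$ is even in $y-c$.
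\end{proof}

\section{Stability and Failure of Scattering}

The compactness in Theorem~\ref{exist} yields stability by the argument of \cite{CL}.

\begin{thm}\label{stab}
If $p^2/n>s_*$, the set $\G_{n,p}$ is stable in the sense of Definition~\ref{defstab}.
\end{thm}

\begin{proof}
We first check that smooth solutions in $X$ conserve the momentum \eqref{Pdef}. By \eqref{qdot},
\[
\partial_ta_m(y)=-\int_\R m_t\cdot(m\times m_x)\,dx=-\int_\R\Delta m\cdot m_x\,dx .
\]
The right side is integrable in $y$, locally uniformly in $t$, and its integral is zero. So $P$ is conserved.

Suppose that the theorem fails. Then there are $\epsilon>0$, smooth solutions $m_k$, and times $t_k$ in their intervals of existence, such that
\[
\dist(m_k(0),\G_{n,p})\to0,\qquad\dist(m_k(t_k),\G_{n,p})\ge\epsilon .
\]
The set $\G_{n,p}$ is invariant under translations and compact up to them. We may thus assume that $m_k(0)$ converges in $Y$ to one of its elements. For large $k$ the degree of $m_k$ is then zero. By the continuity and conservation of $E$, $N$ and $P$, the sequence $m_k(t_k)$ is minimizing for $\lambda(n,p)$. Theorem~\ref{exist} gives $\dist(m_k(t_k),\G_{n,p})\to0$ along a subsequence, a contradiction.
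\end{proof}

Scattering for \eqref{SM} is usually expressed in one of two ways. One requires that $\nabla m\in L^4(\R\times\R^2)$. The other requires that the components of $\nabla m$ in a suitable orthonormal frame approach free Schr\"odinger waves in $L^2$. By the linear dispersive estimate, the second property implies that
\[
K(m(t))\to0\quad\text{as }t\to\infty,\qquad\text{where}\quad K(m)=\sup_{\zeta\in\R^2}\|\nabla m\|_{L^2(\zeta+B_1)} .
\]
Both properties fail near the waves constructed above.

\begin{thm}\label{noscat}
For every $\mathcal E\in(s_*,8\pi)$, equation \eqref{SM} has a global solitary-wave solution of degree zero and energy $\mathcal E$, with $m(t)-\e$ in the Schwartz class. This includes all energies $\mathcal E\in(56\pi/15,4\pi)$.

Moreover, there are a nonempty open set $\mathcal U\subset\{m\in Y:E(m)<4\pi\}$ and a constant $c>0$ such that every smooth solution with $m(0)\in\mathcal U$ satisfies
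\[
K(m(t))\ge c\qquad\text{and}\qquad\|\nabla m(t)\|_4\ge c
\]
throughout its interval of existence. None of these solutions is both global and scattering.
\end{thm}

\begin{proof}
The first assertion follows from Theorems~\ref{exist} and~\ref{props} and formula \eqref{SW}.

For the second, choose $n,p$ with $p^2/n>s_*$ and $\lambda(n,p)<4\pi$. The functional $K$ is translation invariant, is $1$-Lipschitz on $Y$, and is positive on $\G_{n,p}$. By compactness, $K\ge2\epsilon$ on $\G_{n,p}$ for some $\epsilon>0$. Let $\delta$ correspond to this $\epsilon$ in Definition~\ref{defstab}, and put
\[
\mathcal U=\{m\in Y:\ \dist(m,\G_{n,p})<\delta,\ E(m)<4\pi\}.
\]
By Theorem~\ref{stab}, smooth solutions starting in $\mathcal U$ satisfy $K(m(t))\ge\epsilon$. H\"older's inequality then gives $\|\nabla m(t)\|_4\ge\pi^{-1/4}\epsilon$.
\end{proof}

\end{document}
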